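\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\B{\mathbb B}
\def\C{\mathbb C}
\def\CC{\mathcal C}
\def\A{\mathcal A}
\def\LL{\mathcal L}
\def\e{\mathbf e}
\def\ve{\varepsilon}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\dist{\operatorname{dist}}

\title[An intrinsic characterization of strict pseudoconvexity]
{The squeezing function and an intrinsic characterization of strict pseudoconvexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Stein manifold can be compactified by a strictly pseudoconvex boundary of nonisotropic H\"older class $2+\alpha,$ $0<\alpha<1,$ if and only if its Kobayashi distance is complete and Gromov hyperbolic and its Fridman invariant tends to one at the exponential rate $\alpha.$ In particular, a complete Gromov hyperbolic bounded domain whose squeezing function tends to one exponentially is strictly pseudoconvex in suitable holomorphic charts at infinity, however irregular its Euclidean boundary may be.
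\end{abstract}

\maketitle

Let $M$ be a connected complex manifold of dimension $n,$ and let $\B_n$ be the unit ball of $\C^n.$ We write $k_M$ and $\kappa_M$ for the Kobayashi distance and metric, with $k_{\B_1}(0,t)=\tanh^{-1}t.$ The squeezing function $s_M(x)$ is the supremum of those $t$ for which some holomorphic embedding $f:M\to\B_n$ satisfies $f(x)=0$ and $t\B_n\subset f(M).$ The Fridman invariant $h_M(x)$ is the supremum of $\tanh R$ over those $R$ for which the $k_M$-ball of center $x$ and radius $R$ lies in the image of a holomorphic embedding $\B_n\to M.$ One has $s_M\le h_M\le1$ (see \cite{NV}).

If $D\subset\C^n$ is a bounded strictly pseudoconvex domain, then $k_D$ is Gromov hyperbolic \cite{BB} and $s_D$ tends to one at $\partial D$ \cite{DGZ,DFW}. When $\partial D$ is $\CC^{2,\alpha}$-smooth, $1-s_D=O(e^{-\alpha k_D(o,\cdot)})$ for any $o\in D$ \cite{NT}.

In the opposite direction, strict pseudoconvexity was deduced from $s_D\to1$ by A. Zimmer \cite{Z} for convex $\CC^{2,\alpha}$ domains, by S. Joo and K.-T. Kim \cite{JK} for finite type in $\C^2,$ and by N. Nikolov \cite{Nik} at h-extendible points. Recently X. Qin \cite{Q} obtained it for all pseudoconvex $\CC^{2,\alpha}$ domains, answering a question of J.E. Forn{\ae}ss and E.F. Wold, who had shown that $\CC^2$-smoothness does not suffice \cite{FW}. A curvature version for convex domains is in \cite{BGZ}.

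These theorems start from a smooth boundary and determine the sign of its Levi form. Behind them is the problem of recognizing strict pseudoconvexity from the intrinsic geometry alone (see \cite[Question 1]{Z}). Smoothness of the boundary is not intrinsic, as the image of the ball in \cite[Section 4]{FW} shows. So a fully intrinsic criterion has to produce the boundary. The closest results known to us are those of J.S. Bland \cite{Bl1,Bl2} and A. Pinoy \cite{P}, who construct a CR structure at infinity of K\"ahler manifolds whose curvature approaches that of the ball fast enough.

We give a necessary and sufficient condition, with matching exponents. For $(w,z)\in\C\times\C^{n-1}$ put
$$\rho=2\re w-|z|^2,\qquad\|(w,z)\|=|w|^{1/2}+|z|.$$
Let $0<\alpha<1.$ An open set $\Omega\subset\C^n$ is {\it strictly pseudoconvex of class $\Gamma^{2+\alpha}$} in an open set $\mathcal V$ if for each $p\in\partial\Omega\cap\mathcal V$ there is a holomorphic embedding $P_p$ of a neighborhood $\mathcal N$ of $0$ into $\C^n$ with $P_p(0)=p$ and
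\begin{equation}\label{osc}
\mathcal N\cap\{\rho>C\|\cdot\|^{2+\alpha}\}\subset P_p^{-1}(\Omega)\subset\{\rho>-C\|\cdot\|^{2+\alpha}\}.
\end{equation}
Here $\mathcal N,$ $C$ and bounds for $P_p$ and $P_p'(0)^{-1}$ are to be locally uniform in $p.$ This is strict pseudoconvexity in the Folland--Stein scale, where $w$ has weight two. It holds for strictly pseudoconvex $\CC^{2,\alpha}$ boundaries, and at a $\CC^2$-smooth point it forces the Levi form to be positive definite.

We say that $M$ {\it has a strictly pseudoconvex boundary of class $\Gamma^{2+\alpha}$} if $M$ is an open subset of a compact Hausdorff space $\overline M$ with the following property. Each point of $\overline M\setminus M$ has a neighborhood that is homeomorphic to some $\overline\Omega\cap\mathcal V$ as above, by a map which takes its part in $M$ biholomorphically onto $\Omega\cap\mathcal V.$

\begin{theorem}\label{main}
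For a Stein manifold $M,$ a point $o\in M$ and $0<\alpha<1,$ the following are equivalent.

{\rm(a)} $M$ has a strictly pseudoconvex boundary of class $\Gamma^{2+\alpha}.$

{\rm(b)} $k_M$ is a complete Gromov hyperbolic distance, and
$$1-h_M(x)\le Ce^{-\alpha k_M(o,x)},\qquad x\in M.$$
\end{theorem}

Complete hyperbolic domains in $\C^n$ are Stein, and $s_D\le h_D.$ Hence we get a converse to the results of \cite{BB,NT} with no assumption on the boundary.

\begin{corollary}\label{sq}
Let $D\subset\C^n$ be a bounded domain such that $k_D$ is complete and Gromov hyperbolic. If $1-s_D\le Ce^{-\alpha k_D(o,\cdot)}$ with $0<\alpha<1,$ then the complex manifold $D$ has a strictly pseudoconvex boundary of class $\Gamma^{2+\alpha}.$
\end{corollary}

In Bland's setting any exponential rate turns out to be enough, and no derivatives of the curvature are involved.

\begin{corollary}\label{curv}
Let $M$ be a simply connected complete K\"ahler manifold of nonpositive sectional curvature. Suppose that its holomorphic sectional curvatures are $-4+O(e^{-cr}),$ where $r=\dist(o,\cdot)$ and $c>0.$ Then $M$ has a strictly pseudoconvex boundary of class $\Gamma^{2+\alpha}$ for some $\alpha>0.$
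\end{corollary}

The boundary charts are local, and we do not claim that $\overline M$ embeds in $\C^n.$ Some rate of convergence is assumed throughout, so Theorem \ref{main} does not contain the result of \cite{Q}. There the Euclidean normal is given. Our main task is to construct a substitute for it, namely a holomorphic vector field transverse to a boundary that is not yet known to exist. The flow of this field will provide the charts.
\smallskip

We first fix notation and prove three lemmas. ``Far'' means outside a suitable compact subset of $M.$ Constants do not depend on the points considered, and a subscript $L$ marks dependence on $L.$ The Levi form is denoted by $\LL,$ and $\ve_x=e^{-\alpha k_M(o,x)}.$

The Cayley map $(w,z)\mapsto(w-\frac12,z)/(w+\frac12)$ takes $S=\{\rho>0\}$ onto $\B_n,$ and $\e=(\frac12,0)$ to $0.$ The Kobayashi metric of $S$ is $g_S=\LL(-\log\rho),$ and estimates on $S$ refer to it. Put $d=k_S(\e,\cdot)$ and $B_L=\{d<L\}.$ Then
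$$\cosh^2d=|w+\tfrac12|^2/\rho.$$
Let $\A$ be the group generated by the Heisenberg translations, the unitary maps in $z$ and the dilations $\Delta_t(w,z)=(t^2w,tz).$ It is the stabilizer of the boundary point $\infty,$ whose Busemann function is $-\frac12\log\rho.$

\begin{lemma}\label{charts}
Suppose that $k_M$ is a complete distance and $1-h_M(x)\le C\ve_x.$ For far $x$ choose an embedding $\psi_x:S\to M,$ $\psi_x(\e)=x,$ whose image contains the $k_M$-ball about $x$ of radius $R_x=\frac12\log(1/\ve_x)-C.$ Then there is a Hermitian metric $g$ on $M$ with the following properties.

{\rm(i)} $\psi_x^*g-g_S$ and its derivatives of order at most $3$ are $O(\ve_xe^{2d}),$ wherever $\ve_xe^{2d}$ is small.

{\rm(ii)} If $y\in\psi_x(B_L),$ then $\psi_y^{-1}\psi_x$ is $O_L(\ve_x)$-close on $B_L$ to an automorphism of $S.$

{\rm(iii)} $g$ is comparable to $\kappa_M,$ and $\dist_g(o,\cdot)=k_M(o,\cdot)+O(1).$ Moreover, $\psi_x(B_L)$ contains the $k_M$-ball of radius $L-1$ about $x,$ and $\psi_x$ changes distances in $B_L$ by $O_L(\ve_x).$
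\end{lemma}

\noindent{\it Proof.} We use Royden's localization argument. A holomorphic disc centered at $\psi_x(p)$ maps the subdisc of radius $\tanh(R_x-d(p))$ into $\psi_x(S).$ Hence
\begin{equation}\label{roy}
\psi_x^*\kappa_M\le\kappa_S\le(1+C\ve_xe^{2d})\,\psi_x^*\kappa_M\qquad\text{if }d\le R_x-1.
\end{equation}

Next, let $F:\B_n\to\B_n$ be holomorphic, with $F(0)=0$ and $|F'(0)v|\ge(1-\eta)|v|$ for all $v.$ We claim that $F$ is $O(\eta)$-close to a unitary map on each compact set. We may assume that $F'(0)$ is positive Hermitian. For $|v|=1,$ the function $1-\langle F(\zeta v),v\rangle/\zeta$ has nonnegative real part, and its value at $0$ lies in $[0,\eta].$ So $\langle F(Z)-Z,Z\rangle=O(\eta)$ on compact sets. This function is biharmonic, so its $\bar Z$-derivatives are $O(\eta)$ too. This proves the claim.

Let $y=\psi_x(p),$ so that $\ve_y\le\ve_xe^{d(p)}.$ In ball coordinates centered at $p$ and $\e,$ the map $\psi_y^{-1}\psi_x$ is defined on $(\tanh R_y)\B_n.$ By \eqref{roy} and the claim, it is $O_L(\ve_xe^{2d(p)})$-close to an automorphism on the ball of radius $L$ about $p.$ This gives (ii).

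Take a maximal $1$-separated set $\{x_i\}$ of far points, and a partition of unity $\{\chi_i\}$ subordinate to the sets $\psi_{x_i}(B_3),$ with bounded overlap and bounded derivatives in the charts. Put $g=\sum\chi_i\,\psi_{x_i*}g_S$ at far points, and extend $g$ to $M.$ Then (i) follows from the preceding estimate. By \eqref{roy}, the ratio of $|\cdot|_g$ and $\kappa_M$ at a far point $x$ is $1+O(\ve_x).$ This error is integrable along almost minimizing curves from $o,$ for either metric. Together with \eqref{roy}, this gives (iii).\qed
\smallskip

The next proof uses a convex core and the Riccati equation, as in \cite{BM,P}.

\begin{lemma}\label{core}
Under the assumptions of Lemma \ref{charts}, $k_M$ is Gromov hyperbolic if and only if

{\rm(B)} every locally uniform limit of $k_M(o,\psi_x(\cdot))-k_M(o,x),$ as $x$ leaves all compact sets, differs from a Busemann function of $S$ by a bounded function.

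\noindent In this case there is a smooth function $\phi$ on $M,$ equal at far points to twice the $g$-distance from a compact set, such that $e^{-\alpha\phi(x)/2}\asymp\ve_x.$ After composing $\psi_x$ with a rotation about $\e,$ we have, for some $C_0\ge2,$
\begin{equation}\label{phi}
\phi\circ\psi_x=\phi(x)-\log\rho+O(\ve_xe^{C_0d})
\end{equation}
with derivatives of order at most $2,$ wherever the error is small. The automorphism in Lemma \ref{charts}{\rm(ii)} can then be taken in $\A.$
\end{lemma}

\noindent{\it Proof.} Let $u$ be one of the limits in (B). It is $1$-Lipschitz. The geodesics from $\psi_x(p)$ to $o$ yield in the limit a ray from $p$ on which $u$ decreases with unit speed. If $k_M$ is Gromov hyperbolic, any two of these rays stay a bounded distance apart. If (B) holds, they all tend to the center of the Busemann function. In both cases they have a common endpoint. Let $\beta$ be its Busemann function. Then $u-\beta$ is constant on each ray, and the rays approach each other when parametrized by $\beta.$ So $u-\beta$ is constant. Thus Gromov hyperbolicity implies (B), and (B) implies that all the limits are Busemann functions.

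Assume (B). In the chart $\psi_{x_i}$ approximate $k_M(o,\cdot)$ on $B_{10}$ by a Busemann function $\beta_i,$ with an error tending to zero. By Lemma \ref{charts}(ii), neighboring functions $\beta_i$ are $\CC^2$-close. Hence $\tilde r=\sum\chi_i\beta_i$ is an exhaustion that is $\CC^2$-close to a Busemann function in each far chart. So $e^{\tilde r}$ is strictly $g$-convex and has no critical points far away. Let $K$ be a large sublevel set of $\tilde r.$ We may assume that the sectional curvature is at most $-1/2$ outside $K.$

The outward normal geodesics of $\partial K$ never return to $K.$ Along them the shape operator $A$ solves $A'+A^2+R(\cdot,\nu)\nu=0,$ where $\nu$ is the unit tangent, and so $A\ge c>0.$ The normal exponential map is therefore a covering of $M\setminus\operatorname{int}K.$ It is one-to-one over $\partial K,$ hence a diffeomorphism. Thus $r=\dist_g(K,\cdot)$ is smooth outside $K,$ and $g=dr^2+g_r,$ where $g_r\ge e^{2c(r-r')}g_{r'}$ for $r\ge r'.$

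This expansion implies Gromov hyperbolicity. For points $x,y$ let $t(x,y)$ be the highest level $t\le\min(r(x),r(y))$ at which their normal geodesics are within $g_t$-distance $1.$ Put $t(x,y)=0$ if there is no such level. Join $x$ to $y$ by descending to this level, crossing (through $K$ if necessary) and ascending. By expansion,
$$t(x,x')\ge\min\{t(x,y),t(y,x')\}-C.$$
So these paths form uniformly thin triangles. They have bounded diameter when $\dist_g(x,y)\le1.$ These two properties imply hyperbolicity, by the criterion of \cite[Proposition 3.1]{Bow}. Hence $g,$ and with it $k_M,$ is Gromov hyperbolic.

Put $A_0(\nu)=I-\nu\otimes\nu+J\nu\otimes J\nu,$ where $J$ is the complex structure. This is the Hessian of a Busemann function of $S$ with gradient $\nu.$ By Lemma \ref{charts}, $A_0(\nu)$ solves the Riccati equation of $g$ up to $O(e^{-\alpha r}).$ On $\nu^\perp$ we have $A+A_0\ge I,$ so
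$$|A-A_0|'\le-|A-A_0|+Ce^{-\alpha r}.$$
Since $\alpha<1,$ we get $\nabla^2r=A_0(\nabla r)+O(e^{-\alpha r}).$ Let $\phi=2r$ at far points. Rotate $\psi_x$ so that the differentials of $\phi\circ\psi_x$ and $-\log\rho$ at $\e$ are positively proportional. Gronwall's lemma along the geodesics from $\e$ now gives \eqref{phi}. By \eqref{phi}, the automorphism in Lemma \ref{charts}(ii) preserves the gradient of $\log\rho$ up to $O_L(\ve_x).$ A rotation of this size corrects it to an element of $\A.$\qed
\smallskip

We call the gradient lines of $\phi$ {\it normal rays.} Put $\phi_x=2\log\cosh\dist_g(x,\cdot),$ so that $|\phi-\phi(x)|\le\phi_x+C.$ Weights built from distance functions go back to \cite{GW}. What matters here is that $\phi-\phi_x$ is almost plurisubharmonic, so that a large multiple of it can be added to the weight. Vector fields are of type $(1,0),$ and integrals are taken with respect to the Riemannian volume.

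\begin{lemma}\label{hor}
Let $M$ be Stein and satisfy {\rm(b)}, and let $m$ be a large integer. Then $\int e^{-m\phi_x}\le C.$ If $\Psi=2m\phi$ or $\Psi=4m\phi-3m\phi_x,$ then for every smooth compactly supported vector field $Y$ there is a field $u$ such that $Y-u$ is holomorphic and
$$\int|u|^2e^{-\Psi}\le C\int|\bar\partial Y|^2e^{-\Psi}.$$
The constants do not depend on $x.$
\end{lemma}

\noindent{\it Proof.} The curvature of $g$ is bounded, so volumes grow at most exponentially. This gives the first claim.

By \eqref{phi}, $\LL\phi\ge0.99g$ at far points. We claim that $\LL\phi_x\le Cg$ on $M$ and $\LL\phi_x\le1.01g$ outside a compact set independent of $x,$ in the sense of currents. It suffices to find smooth upper barriers with these bounds at each point $y.$ The first bound is the Hessian comparison theorem. For the second, fix a large $L.$ If $\dist_g(x,y)\le L,$ compare with $S,$ where $\LL\phi_x=g_S,$ by Lemma \ref{charts}(i). Otherwise take $p$ on a shortest geodesic from $y$ to $x$ with $\dist_g(p,y)=L,$ and use the barrier
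$$2\log\cosh(\dist_g(x,p)+\dist_g(p,\cdot)).$$
Its Levi form at $y$ is at most $(1+Ce^{-2L}+o(1))g$ as $y$ leaves compact sets.

The function $-e^{-\phi/2}$ is strictly plurisubharmonic at far points. Patching it by a regularized maximum with a strictly plurisubharmonic function on $M,$ we get a {\it bounded} smooth strictly plurisubharmonic function $\sigma$ on $M.$ For a large constant $C$ we then have $\LL(\Psi+C\sigma)\ge\frac m2g$ everywhere. By Richberg's theorem \cite[I.5.21]{Dem}, a further bounded change makes the weight smooth, with Levi form at least $\frac m3g.$ For large $m$ the Nakano curvature of $TM\otimes\det TM$ with this weight is at least $g.$ H\"ormander's estimate for $(n,1)$-forms with values in this bundle \cite[VIII.6.1]{Dem} gives $u.$\qed

\begin{proposition}\label{field}
Let $M$ be Stein and satisfy {\rm(b)}. For every normal ray there is a holomorphic vector field $E$ on $M$ such that the function $a=E(e^{-\phi})$ is bounded, tends to $1$ along the ray, and satisfies, for far $x,$
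\begin{equation}\label{E}
|\nabla a(x)|\le C\ve_x,\qquad e^{-\phi(x)}\psi_x^*E=a(x)\partial_w+O_L(\ve_x)\quad\text{on }B_L.
\end{equation}
\end{proposition}

\noindent{\it Proof.} Fix $m\ge C_0+n+2$ as in Lemma \ref{hor}. Let $t\ge0$ and $b=\phi-t.$ Let $f$ be a vector field supported in $\{b\le0\}$ with $\int|f|^2e^{-2mb}\le1,$ and let $E$ be its orthogonal projection onto the holomorphic fields in $L^2(e^{-2mb}).$ The mean value inequality gives $|E|\le Ce^{mb}.$ In Steps 2 and 3 we estimate $E$ with constants independent of $t$ and $f.$ In Step 4 we choose $t$ and $f.$
\smallskip

{\it Step 1. A mean value formula.} For $p=(w,z)$ and $q=(w',z')$ in $S,$ put $\rho(p,q)=w+\bar w'-\langle z,z'\rangle.$ Then
$$\cosh^2k_S(p,q)=\frac{|\rho(p,q)|^2}{\rho(p)\rho(q)}.$$
Extend a unit vector $v$ at $q$ to the field $v^q$ that is constant in ball coordinates centered at $q.$ It generates projective transformations, so its components are polynomials in $(w,z)$ of degree at most $2.$ Put $X_q=\rho(\cdot,q)^{-2m}v^q.$ If $V$ is a holomorphic field and $\chi\ge0$ is a nonzero compactly supported function of $k_S(\cdot,q),$ then
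\begin{equation}\label{mv}
\int_S\chi\,\langle V,X_q\rangle\rho^{2m}=c_\chi\langle V(q),v\rangle,
\end{equation}
where $c_\chi>0$ increases with $\chi.$ Indeed, averaging over the rotations about $q$ gives this formula for the integral of $\chi\langle U,v^q\rangle\cosh^{-4m}k_S(\cdot,q),$ with any holomorphic $U$ in place of $V.$ Now take $U=\rho(\cdot,q)^{2m}V.$
\smallskip

{\it Step 2. A derivative of high order is small.} Suppose that
$$|E|\le G:=\Lambda(e^b+\tau e^{mb})\quad\text{on }M,$$
where $\Lambda\ge1$ and $\tau\ge0.$ We claim that, if $b(x)$ is large in terms of $L,$ then
\begin{equation}\label{high}
|\partial_w^{4m}\psi_x^*E|\le C_L\,\epsilon\,G(x)\quad\text{on }B_L,\qquad\epsilon:=e^{-\alpha b(x)/2}.
\end{equation}
In this step the constants may depend on $L,$ but not on $\Lambda$ or $\tau.$ Note that $\ve_x\le C\epsilon$ and $G\le CG(x)e^{m\phi_x}.$

Let $q\in B_L$ and $R=C_0^{-1}\log(1/\epsilon)-C.$ Let $\chi$ be a fixed cutoff function of $\log\cosh^2k_S(\cdot,q)-2R,$ equal to $1$ where this quantity is negative and to $0$ where it exceeds $1.$ Then Lemma \ref{charts}(i) and \eqref{phi} apply on $\operatorname{supp}\chi.$ On this set the field $V=\psi_x^*E/G(x)$ satisfies $|V|\le Ce^{2md},$ and also $\phi_x\le2d+C$ and $b>0.$

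Let $T=\partial/\partial\im w$ and $Y=T^{4m}(\chi X_q).$ Since $T$ preserves $g_S$ and $\rho,$ formula \eqref{mv} for $\partial_w^{4m}V$ and integration by parts give
$$c_\chi\langle\partial_w^{4m}V(q),v\rangle=\int_S\langle V,Y\rangle\rho^{2m}.$$
We have $|\rho(\cdot,q)|\asymp|w+\frac12|\ge\frac12.$ Hence $T^j\chi$ and $\bar\partial T^j\chi$ are $O(|w+\frac12|^{-j}),$ and the components of $T^jX_q$ are $O(|w+\frac12|^{2-2m-j}).$ The $g_S$-length of a vector is at most $C|w+\frac12|/\rho$ times its Euclidean length. Therefore
\begin{equation}\label{Y}
\rho^{2m}(|Y|+|\bar\partial Y|)\le C\rho^{2m-1}|w+\tfrac12|^{-4m}\le Ce^{-(4m-2)d}.
\end{equation}

Regard $Y$ as a field on $M.$ Spheres in $S$ have area $O(e^{2nd}).$ By Lemma \ref{charts}(i), \eqref{phi} and \eqref{Y}, the last integral differs from
$$I=\frac1{G(x)}\int_M\langle E,Y\rangle e^{-2m(\phi-\phi(x))}$$
by at most $C\epsilon\int_Se^{(C_0+2-2m)d}\le C\epsilon.$

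Apply Lemma \ref{hor} with $\Psi=4m(\phi-\phi(x))-3m\phi_x.$ The form $\bar\partial Y$ is supported where $d\ge R-C,$ and $|\bar\partial Y|^2e^{-\Psi}\le Ce^{(4-2m)d}$ by \eqref{Y}. So
$$\int|u|^2e^{-\Psi}\le Ce^{(4+2n-2m)R}\le C\epsilon^2.$$
Since $\Psi\le2m(\phi-\phi(x))+C,$ the holomorphic field $Y-u$ lies in $L^2(e^{-2mb}).$ It is therefore orthogonal to $E-f.$ The supports of $f$ and $Y$ are disjoint, so
\begin{align*}
G(x)^2|I|^2&=\Big|\int\langle E-f,u\rangle e^{-2m(\phi-\phi(x))}\Big|^2\\
&\le C\epsilon^2\int|E-f|^2e^{-3m\phi_x}
\le C\epsilon^2\Big(G(x)^2\int e^{-m\phi_x}+1\Big).
\end{align*}
As $G(x)\ge1,$ we get $|I|\le C\epsilon,$ and \eqref{high} follows.
\smallskip

{\it Step 3. An iteration of Campanato type.} Put $V_x=e^{-b(x)}\psi_x^*E.$ Let $c_x$ be the $\partial_w$-component of $V_x(\e),$ and set
$$\omega_x=\sup_{B_2}|V_x-c_x\partial_w|,\qquad\gamma_x=e^{-\alpha b(x)/2}\,G(x)e^{-b(x)}.$$
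Let $L$ be large, and let $x$ lie on the normal ray through $y,$ at distance $L$ beyond $y.$ Assume that $b(y)$ is large in terms of $L.$ By Lemma \ref{core}, $\psi_y^{-1}\psi_x$ equals $\Delta_{e^{-L}}$ on $B_3,$ up to a unitary map in $z$ and an error $O_L(\ve_y).$

Let $W$ be the Taylor polynomial in $w,$ at $w=\frac12$ and of degree $4m-1,$ of $V_y-c_y\partial_w.$ By Cauchy's estimates its components are holomorphic and $O(\omega_y)$ for $|w|\le1,$ $|z|\le\frac14,$ with a constant independent of $L.$ By \eqref{high},
$$V_y=c_y\partial_w+W+O_L(\gamma_y)\quad\text{on }\Delta_{e^{-L}}(B_3).$$
On $B_3$ the field $e^{-2L}\Delta_{e^{-L}}^*W$ equals $W_0(0)\partial_w+O(e^{-L}\omega_y),$ where $W_0$ is the $\partial_w$-component of $W.$ Consequently
\begin{equation}\label{it}
\omega_x\le Ce^{-L}\omega_y+C_L\gamma_y,\qquad|c_x-c_y|\le C\omega_y+C_L\gamma_y.
\end{equation}
Since $\alpha<1,$ we can fix $L$ so that $Ce^{-L}\le\frac12e^{-\alpha L}.$

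Sum \eqref{it} along the normal rays, starting from the shell $b_1\le b<b_1+2L.$ Using $|E|\le Ce^{mb}$ in and below this shell, and the fact that $Ge^{-b}$ increases with $b,$ we obtain
$$|E|\le C(b_1)e^b+Ce^{-\alpha b_1/2}G\quad\text{on }M.$$
Fix $b_1$ so that $Ce^{-\alpha b_1/2}\le\frac12.$ For $\tau>0$ there is a least admissible $\Lambda\ge1,$ and the last inequality bounds it independently of $\tau.$ Letting $\tau\to0$ gives $|E|\le Ce^b.$

Now use \eqref{it} with $\tau=0.$ It yields $\omega_x\le Ce^{-\alpha b(x)/2}.$ By \eqref{phi} and Cauchy's estimates, the function $\tilde a=E(e^{-b})$ satisfies $\tilde a\circ\psi_x=c_x+O(e^{-\alpha b(x)/2})$ in $\CC^1(B_1).$ Hence, for large $b(x),$
\begin{equation}\label{reg}
|\nabla\tilde a(x)|\le Ce^{-\alpha b(x)/2},\qquad V_x=\tilde a(x)\partial_w+O_L(e^{-\alpha b(x)/2})\quad\text{on }B_L.
\end{equation}
Here we passed from $B_2$ to an arbitrary $B_L$ by means of the transition maps, which are close to $\A.$ In particular, $\tilde a$ has a limit along each normal ray.
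\smallskip

{\it Step 4. The limit can be made nonzero.} Let $y$ be a far point of the given ray. Take $t=\phi(y)+3$ and $f=\psi_{y*}(\chi X_\e),$ where $v=\partial_w$ and $\chi$ is a fixed small radial function supported in $B_1.$ As $y$ tends to infinity along a suitable sequence, $\psi_y^*E$ converges locally uniformly to a holomorphic field $V\in L^2(S,\rho^{2m}).$

Let $U\in L^2(S,\rho^{2m})$ be holomorphic. Cut it off outside $B_R,$ transfer it to $M$ by $\psi_y,$ and correct it by Lemma \ref{hor} with $\Psi=2m\phi.$ The result is orthogonal to $E-f.$ Letting $y$ and then $R$ tend to infinity, we find that $V-\chi X_\e$ is orthogonal to $U.$ Formula \eqref{mv} extends to $\chi\equiv1$ for such $U,$ and it follows that $V=cX_\e$ with $c>0.$

On $\{z=0\}$ we have $X_\e=(w+\frac12)^{2-2m}\partial_w.$ So, for each fixed $\ell,$ the value of $\tilde a$ at distance $\ell$ beyond $y$ on the ray tends to a number that is at least $c.$ By \eqref{reg}, this value is within $Ce^{-\alpha\ell}$ of the limit of $\tilde a$ along the ray. Choosing first $\ell$ and then $y,$ we make that limit nonzero. A constant multiple of $E$ has the required properties.\qed
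\smallskip

\noindent{\it Proof of Theorem \ref{main}.} (b)$\Rightarrow$(a). Let $\overline M$ be the completion of $M$ in the metric $e^{-\phi}g.$ The tails of the normal rays have uniformly small length in this metric. Hence $\overline M$ is compact, $M$ is open in it, and every point of $\overline M\setminus M$ is the limit of a normal ray. Fix such a ray, and take $E$ from Proposition \ref{field}.

Choose $y$ on the ray with $\eta=\ve_y$ small. The constants below do not depend on $\eta.$ Put $\lambda=e^{\phi(y)-\phi},$ and multiply $E$ by $e^{-\phi(y)}.$ Then $E\lambda=a,$ $a(y)=1+O(\eta),$ $\ve_x\le C\eta\lambda(x)^{\alpha/2}$ and $|E|\le C/\lambda.$
\smallskip

{\it The chart.} Using the complex flow of $E,$ set
$$\Theta(w,z)=\exp\big((w-\tfrac12)E\big)\,\psi_y(\tfrac12,z),\qquad|\im w|<\tfrac12,\ |z|<\tfrac12,$$
first for $\re w$ near $\frac12.$ Continue $\Theta$ by decreasing $\re w$ as long as the flow exists. By \eqref{E}, $\Theta$ is $O_L(\eta)$-close to $\psi_y$ on the part of $B_L$ where $\re w\le\frac12$ in this box. We also write $\lambda$ and $a$ for their compositions with $\Theta.$ Then
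\begin{equation}\label{slice}
\partial_w\lambda=a,\qquad|\nabla_wa|\le C\eta\lambda^{\alpha/2-1}.
\end{equation}
Integrating along a trajectory, we see that $a=1+O(\eta)$ on all of it, and that it ends exactly when $\lambda$ reaches $0.$ Thus $\Theta$ is locally biholomorphic on a set
$$\Omega=\{\varphi(\im w,z)<\re w<\tfrac12,\ |\im w|<\tfrac12,\ |z|<\tfrac12\}.$$
Here $\varphi=\frac12|z|^2+O(\eta)$ is continuous, and $\lambda\asymp\re w-\varphi.$

The map $\Theta$ is injective. Otherwise some trajectory would return to the image of the face $\re w=\frac12,$ on which $\lambda>\frac12.$ This is impossible, because $\lambda$ decreases along trajectories and $\Theta$ is close to $\psi_y$ where $\lambda\ge\frac12.$

By \eqref{slice}, each slice of $\Omega$ with $z$ fixed is bounded below by a Lipschitz graph of slope $O(\eta).$ The Hardy--Littlewood argument in the slice then gives
\begin{equation}\label{hl}
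|a(w,z)-a(w',z)|\le C\eta|w-w'|^{\alpha/2}.
\end{equation}

{\it The osculating coordinates.} Fix $p=(w_0,z_0)$ on the graph of $\varphi,$ with $|\im w_0|,|z_0|\le\frac14.$ Let $a_0$ be the limit of $a(\cdot,z_0)$ at $w_0.$ For $j\ge1$ put
$$y_j=\Theta\big(w_0+4^{-j}/(2a_0),z_0\big),\qquad\eta_j=\eta2^{-\alpha j}.$$
By \eqref{slice} and \eqref{hl}, $a(y_j)=a_0+O(\eta_j)$ and $\lambda(y_j)=4^{-j}(1+O(\eta_j)).$ Define
$$\theta_j(w,z)=\exp\big((w-\tfrac12)4^{-j}E/a_0\big)\,\psi_{y_j}(\tfrac12,z).$$
On the convex set $\{|w|\le4,\ |z|\le\frac12,\ \rho\ge\frac1{10}\}$ we have, by \eqref{E} and \eqref{phi},
\begin{equation}\label{theta}
\psi_{y_j}^{-1}\theta_j=\mathrm{id}+O(\eta_j),\qquad\lambda\circ\theta_j=4^{-j}(\rho+O(\eta_j)).
\end{equation}
Moreover, $\theta_j(w,0)=\Theta(w_0+4^{-j}w/a_0,z_0).$ Hence $\theta_{j+1}^{-1}\theta_j$ maps $(w,0)$ to $(4w,0)$ and $\partial_w$ to $4\partial_w.$ It is also $O(\eta_j)$-close to $\A.$ After rotating the charts successively in $z,$ we get
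$$\theta_{j+1}^{-1}\theta_j(w,z)=\Delta_2\big(w+\mu_j(z),z+\nu_j(z)\big),$$
where $\mu_j$ and $\nu_j$ are holomorphic and $O(\eta_j)$ for $|z|\le\frac15,$ and vanish at $0.$ For the same reason,
\begin{equation}\label{tri}
\theta_j^{-1}\Theta(w,z)=\Delta_{2^j}\big(a_0(w-w_0)+H_j(z),Z_j(z)\big)
\end{equation}
near the segment from $\Theta^{-1}(y_j)$ to $\Theta^{-1}(y_{j+1}).$ The functions $H_j$ and $Z_j$ vanish at $z_0,$ and
$$H_{j+1}=H_j+4^{-j}\mu_j(2^jZ_j),\qquad Z_{j+1}=Z_j+2^{-j}\nu_j(2^jZ_j).$$

Since $\Theta$ is close to $\psi_y,$ on $|z-z_0|\le\frac18$ the function $H_1$ is bounded and $Z_1$ is $O(\eta)$-close to a unitary map $U$ of $z-z_0.$ We have $|\nu_j(z)|\le C\eta_j|z|$ and $\sum\eta_j\le C\eta.$ By induction, $H_j$ and $Z_j$ are holomorphic for $|z-z_0|\le2^{-j-2},$ and $|Z_j-U(z-z_0)|\le C\eta|z-z_0|$ there. On $|z-z_0|\le2^{-j-3}$ it follows that
$$Z_{j+1}-Z_j=O(2^{-(1+\alpha)j}),\qquad H_{j+1}-H_j=O(2^{-(2+\alpha)j}).$$
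By Cauchy's estimates, the linear parts of $Z_j$ at $z_0$ converge to an invertible affine map $Z_\infty.$ The Taylor polynomials of degree $2$ of $H_j$ converge to a polynomial $H_\infty.$ The Taylor remainders are controlled by
$$\sum_{i<j}2^{-(1+\alpha)i}4^{i-j}\le C2^{-(1+\alpha)j},\qquad\sum_{i<j}2^{-(2+\alpha)i}8^{i-j}\le C2^{-(2+\alpha)j},$$
where $\alpha<1$ is used again. So, for $|z-z_0|\le2^{-j-3},$
$$Z_j=Z_\infty+O(2^{-(1+\alpha)j}),\qquad H_j=H_\infty+O(2^{-(2+\alpha)j}).$$

Let $P_p$ be the inverse of the polynomial automorphism
$$(w,z)\mapsto\big(a_0(w-w_0)+H_\infty(z),Z_\infty(z)\big).$$
Both maps have coefficients bounded uniformly in $p.$ For large $j$ we obtain
$$\theta_j^{-1}\Theta P_p\Delta_{2^{-j}}=\mathrm{id}+O(2^{-\alpha j})$$
on a small ball about $\e$ independent of $j$ and $p.$ Indeed, $P_p\Delta_{2^{-j}}$ maps this ball into $\Omega,$ since \eqref{theta} keeps $\lambda$ away from $0$ as long as \eqref{tri} holds, and \eqref{tri} persists by analytic continuation.

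We now verify \eqref{osc}, working in the coordinates given by $P_p.$ Let $c2^{-j-1}<\|(w,z)\|\le c2^{-j},$ with $c$ small and $j$ large. At the point $q=(4^{-j}/2,z)$ we have $\lambda-\rho=O(2^{-(2+\alpha)j})$ by \eqref{theta}, and $a=a_0+O(2^{-\alpha j})$ by \eqref{E}. The segment from $q$ to $(w,z)$ is almost parallel to the real $w$-axis. Hence its part in $P_p^{-1}(\Omega)$ is an initial subsegment. There
$$\partial_w(\lambda-\rho)=a/a_0-1=O(2^{-\alpha j})$$
by \eqref{hl}, and so $\lambda-\rho=O(2^{-(2+\alpha)j})$ all along it. If $(w,z)\in P_p^{-1}(\Omega),$ then $\lambda(w,z)>0,$ and so $\rho(w,z)>-C2^{-(2+\alpha)j}.$ Otherwise $\lambda$ tends to $0$ at the end of the subsegment. Since $\rho$ decreases along the segment, $\rho(w,z)\le C2^{-(2+\alpha)j}.$ This proves \eqref{osc}.
\smallskip

{\it The topology.} The map to which $\Delta_{2^j}$ is applied in \eqref{tri} has a bounded differential with bounded inverse at $z=z_0.$ By \eqref{theta}, on the part of $\Omega$ where $|\im w|,|z|\le\frac14,$
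$$C^{-1}|v|\le\lambda^{1/2}|\Theta_*v|_g\le C\lambda^{-1/2}|v|,$$
where $|v|$ is the Euclidean length. The right inequality shows that $\lambda$ and $\varphi$ are Lipschitz. It also shows that two points at a small Euclidean distance $\delta$ are at distance $O(\delta^{1/2})$ in the metric $\lambda g$: increase $\re w$ by $C\delta,$ cross, and descend. By the left inequality, a path of small $\lambda g$-length starting in $\Theta(\Omega\cap\mathcal V),$ where $\mathcal V=\{|w|<\frac18,|z|<\frac18\},$ stays in $\Theta(\Omega)$ and has comparably small Euclidean length. Hence $\Theta$ extends to a homeomorphism of $\overline\Omega\cap\mathcal V$ onto an open subset of $\overline M.$

Finally, fix a large $\ell.$ For small $\eta$ the point of our ray at distance $\ell$ beyond $y$ has coordinates close to $(e^{-2\ell}/2,0).$ The rest of the ray has $\lambda g$-length $e^{-\ell}.$ So its limit lies in the chart, and (a) is proved.
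\smallskip

(a)$\Rightarrow$(b). Relatively compact parts of finitely many charts cover $\overline M\setminus M.$ Let $x$ lie in such a part, at a small Euclidean distance $\delta=\delta(x)$ from $\partial\Omega.$ Let $p$ be a nearest boundary point, and use the coordinates given by $P_p.$ Let $\mathcal U$ be the part of $M$ where $\|(w,z)\|<c,$ with $c$ small and fixed. By \eqref{osc}, $|z|^2\le3|w|$ and $|\arg w|\le3\pi/5$ on $\mathcal U.$

We localize $\kappa_M$ by peak and antipeak functions, as in \cite{S,G}. On $\mathcal U$ the function $|w|^2+|z|^2-\re w^{3/4}$ is strictly plurisubharmonic and comparable to $-|w|^{3/4}.$ Its maximum with a small negative constant extends to a negative plurisubharmonic function $u$ on $M,$ constant outside $\mathcal U.$ Let $\chi$ be a smooth positive function on $M$ that equals $|w|^2+|z|^2$ near $p$ and is constant outside a small neighborhood of $p.$ For large $C$ the function $v=\chi e^{Cu}$ is plurisubharmonic. It satisfies $v\le C|u|,$ and it is bounded below by a positive constant outside $\mathcal U.$

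If $f:\B_1\to M$ is holomorphic, then the circular means of $v\circ f$ are at most $C|u(f(0))|.$ Hence $v(f(\zeta))\le C|u(f(0))|/(1-|\zeta|).$ So $f$ maps the disc of radius $1-C|u(f(0))|$ into $\mathcal U,$ and
\begin{equation}\label{loc}
\kappa_M\ge(1-C|w|^{3/4})\,\kappa_{\mathcal U}\quad\text{on }\mathcal U.
\end{equation}

Let $Z$ be $\Delta_{\delta^{-1/2}}$ followed by the Cayley map, and put $\epsilon=\delta^{\alpha/2}.$ At $x$ we have $|w|+|z|\le C\delta$ and $\re w\ge\delta/C,$ so $|Z(x)|$ stays away from $1.$ In the dilated coordinates the error in \eqref{osc} is at most $C\epsilon|w+\frac12|^2,$ while $1-|Z|^2=\rho/|w+\frac12|^2.$ Therefore
$$(1-C\epsilon)\B_n\subset Z(\mathcal U)\subset(1+C\epsilon)\B_n.$$
Where $|Z|\le1-2C\epsilon,$ the undilated coordinate satisfies $|w|=O(\delta/\epsilon)=O(\delta^{1/2}).$ By \eqref{loc}, a curve from $x$ that leaves this set has $\kappa_M$-length at least
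$$(1-O(\delta^{3/8}))\big(\tfrac12\log(1/\epsilon)-O(1)\big)\ge\tfrac12\log(1/\epsilon)-O(1).$$
Thus
\begin{equation}\label{frid}
1-h_M(x)\le C\delta(x)^{\alpha/2}.
\end{equation}

A finite sum of the functions $u$ is strictly plurisubharmonic at all far points. Adding a small multiple of a cut-off strictly plurisubharmonic function on $M,$ we get a bounded strictly plurisubharmonic function. So $k_M$ is a distance \cite{S}. It is complete, because its balls of some fixed radius are relatively compact.

In the dilated coordinates, \eqref{osc} and \eqref{loc} show that on each $B_L$
$$k_M=k_S+O_L(\epsilon),\qquad\log\delta(\cdot)=\log\rho+\mathrm{const}+O_L(\epsilon).$$
Hence a step of $k_M$-length at most $1$ from $x$ multiplies $\delta$ by at most $e^2(1+C\delta^{\alpha/2})$ and moves the point by $O(\delta^{1/2})$ in the Euclidean metric. Some step of length $1+O(\delta^{\alpha/2})$ multiplies $\delta$ by $e^2(1+O(\delta^{\alpha/2})).$ Iterate such steps until $\delta$ can reach a small fixed value. The errors and the displacements are dominated by geometric series, so we stay in the chart and obtain
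$$k_M(o,x)=\tfrac12\log(1/\delta(x))+O(1).$$
With \eqref{frid}, this gives $1-h_M(x)\le C\ve_x.$ It also gives property (B), when the embeddings $\psi_x$ are obtained from $Z^{-1}$ on $(1-C\epsilon)\B_n.$ By Lemma \ref{core}, $k_M$ is Gromov hyperbolic.\qed
\smallskip

\noindent{\it Proof of Corollary \ref{curv}.} Let $g$ be the given metric. The manifold $M$ is Stein \cite{GW}. The argument of Lemma \ref{core}, with $K$ a large ball, shows that $g$ is Gromov hyperbolic and that $\nabla^2r-A_0(\nabla r)\to0.$ As in Lemma \ref{hor}, there is then a bounded smooth strictly plurisubharmonic function $\sigma.$ The holomorphic sectional curvature of $e^\sigma g$ is bounded above by a negative constant. By the Ahlfors--Schwarz lemma, $\kappa_M\ge C^{-1}|\cdot|_g.$

For far $x$ let $R=\theta r(x),$ with $\theta>0$ small. Compose $\exp_x^{-1}$ with the exponential map of $\B_n$ at $0.$ This gives a diffeomorphism $Z$ of the $g$-ball $B(x,R)$ onto $(\tanh R)\B_n.$ Comparison of Jacobi fields yields $|\bar\partial Z|\le Ce^{CR-cr(x)}.$ Apply H\"ormander's estimate on $B(x,R),$ with weight a multiple of $\phi_x,$ and then the De Giorgi--Moser local bound. We obtain a holomorphic map $F$ with $|F-Z|\le Ce^{CR-cr(x)}$ on $B(x,R-1).$

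For small $\theta$ this error is $o(e^{-2R}).$ So the restriction of $F$ to $B(x,R-1)$ is proper and of degree one over $(\tanh(R-2))\B_n.$ Its fibers there are finite, since $M$ is Stein. Hence it is biholomorphic over this ball, and the image of its inverse contains $B(x,R-3).$ The gradient estimate for $F$ at $x$ gives $\kappa_M\le C|\cdot|_g.$ Thus $k_M$ is comparable to $\dist_g,$ so it is complete and Gromov hyperbolic. Moreover, $1-h_M(x)\le Ce^{-R/C}\le Ce^{-\alpha k_M(o,x)}$ for some $\alpha\in(0,1).$ Theorem \ref{main} applies.\qed

\end{document}
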